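# Gradient estimates and limit spaces under $L^1$ Ricci bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider complete Riemannian manifolds that are doubling and support an $L^1$-Poincaré inequality. We bound the gradient of a solution of $\Delta v=f$ at a point by the exponential of a linear potential of the negative Ricci curvature at that point, with no smallness assumption. In particular, $L^p$-gradient estimates hold for every $p$ under a Kato bound of any size. The same method shows that Gromov–Hausdorff limits of such manifolds are rectifiable if the negative Ricci curvature is bounded in $L^1$, and are bi-Lipschitz to RCD spaces if it tends to zero in $L^1$. Counterexamples show that the Poincaré inequality cannot be dropped from the gradient estimates, and that the exponent $1$ cannot be lowered in the limit theorem.

## 1. Introduction

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n\ge2$, with volume measure $\mu$ and Laplacian $\Delta\le0$. We write $|S|=\mu(S)$, and $\langle f\rangle_S$ for the mean of $f$ over $S$. For $K\in\mathbb R$, let $\rho_K$ be the negative part of the least eigenvalue of $\operatorname{Ric}-Kg$, and put $\rho=\rho_0$. We ask how much negative curvature is compatible with the *$L^p$-gradient estimate*
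$$\|\nabla v\|_p\le C(\|v\|_p+\|\Delta v\|_p),\qquad v\in C_c^\infty(M).\tag{1.1}$$

For $1<p\le2$ there is no restriction [CD]. For $p>2$, the estimate holds if $\rho$ is bounded [CTT]. Marini, Pigola and Veronelli [MPV] showed that it can fail in general. Building on [DWZ], they also proved it when $\rho_K$ is locally small in $L^q$, with $q>n/2$ and $p\le2q$; see also [MMPV].

A weaker hypothesis is smallness of the Kato constant
$$k_T=\sup_x\int_0^TP_t\rho(x)\,dt,\qquad P_t=e^{t\Delta};$$
see [Ca]. Carron, Mondello and Tewodrose [CMT2] proved that if $k_T<1/(n-2)$, then $M$ is bi-Lipschitz to an RCD space. The global results of [De, CDS] allow large curvature on a compact set, but require smallness at infinity and a spectral condition. Smallness enters these arguments because the term $\int\rho|\nabla v|^2$ in Bochner's formula has to be absorbed.

In this paper we replace that term by $\int\rho$. For $R_0\in(0,\infty]$, we say that $M$ satisfies $\mathrm{PI}(R_0)$ with constant $C_0$ if, for every ball $B$ of radius $r\le R_0$ and every smooth $f$,
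$$|2B|\le C_0|B|,\qquad \int_B|f-\langle f\rangle_B|\le C_0\,r\int_B|\nabla f|.$$
This condition is invariant under bi-Lipschitz changes of metric, and by itself it does not imply (1.1). We measure curvature by the potential
$$W(x,R)=\int_0^R r\,\langle\rho\rangle_{B(x,r)}\,dr .$$

**Theorem A.** *Let $M$ satisfy $\mathrm{PI}(R_0)$ with constant $C_0$. There is $C=C(C_0)$ such that, if $B=B(x,R)$ with $R\le R_0$, and $v$ and $\Delta v$ are bounded on $B$, then*
$$|\nabla v(x)|\le C\,e^{CW(x,R)}\Big(R^{-1}\sup_B|v|+R\sup_B|\Delta v|\Big).$$

Only the potential at $x$ appears, and it may be arbitrarily large. Under $\mathrm{PI}(\sqrt T)$, the Gaussian lower bound for the heat kernel $p_t$ gives $W(x,\sqrt T)\le Ck_T$. Thus the next statement applies whenever the Kato constant is finite.

**Corollary B.** *Suppose that $M$ satisfies $\mathrm{PI}(R_0)$ and that $W_*=\sup_xW(x,R_0)<\infty$. Then, with $C=C(C_0,W_*)$,*
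$$|\nabla_xp_t(x,y)|\le \frac{C}{\sqrt t\,|B(y,\sqrt t)|}\,e^{-d(x,y)^2/Ct},\qquad t\le R_0^2,$$
$$\|\nabla v\|_p\le C\big(r^{-1}\|v\|_p+r\|\Delta v\|_p\big),\qquad 1\le p\le\infty,\quad r\le R_0,\quad v\in C_c^\infty(M).$$
*If $R_0=\infty$ and $M$ is noncompact, the Riesz transform $\nabla(-\Delta)^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$.*

Our second theorem concerns limit spaces. Cheeger and Colding [CC] proved that limits of manifolds with Ricci curvature bounded below are rectifiable. Their theory has been extended to small $L^q$ bounds with $q>n/2$ [PW, Ke] and to small Kato bounds [CMT1, CMT2]. Once doubling and the Poincaré inequality are granted, the relevant exponent turns out to be $1$ in every dimension.

**Theorem C.** *Let $(M_i,o_i)$ be complete $n$-manifolds satisfying $\mathrm{PI}(1)$ with a common constant. Normalize their measures by $\mu_i(B(o_i,1))=1$, and suppose that they converge to $(X,d,\mu,o)$ in the pointed measured Gromov–Hausdorff sense.*

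1. *If $\int_{B(o_i,R)}\rho_K\,d\mu_i\to0$ for every $R$, then $(X,d',\mu)$ is an $\mathrm{RCD}^*(K,n)$ space for some distance $d'$ that is bi-Lipschitz equivalent to $d$.*
2. *If $\sup_i\int_{B(o_i,R)}\rho\,d\mu_i<\infty$ for every $R$, then $X$ is rectifiable. That is, $\mu$-almost all of $X$ is covered by countably many Borel sets $E_j$, each bi-Lipschitz to a subset of some $\mathbb R^{k_j}$ with $k_j\le n$, and $\mu|_{E_j}\ll\mathcal H^{k_j}$.*

Collapsing is allowed. Both theorems rest on a Bochner inequality whose error is the $L^1$ norm of $\rho_K$. To prove it, we compare $v$ with the solution $u$ of a nonlinear problem whose flux $Y$ equals $\nabla u$ for moderate gradients and is essentially bounded. The curvature term $\operatorname{Ric}(Y,Y)$ is then controlled by $\rho_K$ alone. An $L^1$ penalty forces $u=v$ outside a set of measure at most $C\int\rho_K$.

Several ingredients are borrowed. Second-order estimates for the flux of a quasilinear equation appear in [CM], and compact support caused by an $L^1$ penalty goes back to [Br]. Obstacle problems were recently applied to Riesz transforms in [CJLL], following Ouyang, Spector and Stockdale. We also use Lipschitz truncation [AF] and an iteration in the manner of [KM]. The blow-up argument for rectifiability is modelled on [CC, MN].

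**Remark 1.1.** Here $\mathrm{PI}$ is a hypothesis, whereas under the smallness conditions above it is a conclusion. In particular, $k_T<1/(n-2)$ implies $\mathrm{PI}(\sqrt T)$ by [CMT2], so our results apply in that case. We do not know whether an $L^2$-Poincaré inequality would suffice.

**Remark 1.2.** The exponential in Theorem A cannot be improved. Consider the metrics $(|x|^2+\varepsilon)^{2\beta}dx^2$ on $\mathbb R^2$ used in [MPV]. In geodesic polar coordinates they read $ds^2+\omega(s)^2d\theta^2$ with $1\le\omega'\le1+2\beta$, so they satisfy $\mathrm{PI}(\infty)$ uniformly. As $\varepsilon\to0$ one has $W(0,1)\le C\log(1/\varepsilon)$, while the harmonic function $x_1$ has gradient of length $\varepsilon^{-\beta}$ at the origin.

The last part of the paper tests the hypotheses.

**Theorem D.**

1. *For $n\ge3$ there is a complete $n$-manifold with $|B(x,r)|\asymp r^n$ and $\sup_xW(x,1)<\infty$ on which (1.1) fails for every $p\in(2,\infty]$.*
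2. *For $n\ge2$ there are complete $n$-manifolds satisfying $\mathrm{PI}(\infty)$ uniformly, with $\int_{B(o_i,R)}\rho^q\,d\mu_i\to0$ for all $R$ and all $0<q<1$, whose limit is not rectifiable.*

## 2. A Bochner inequality with an $L^1$ error

The goal of this section is Proposition 2.5. We begin by recording the standard facts that we use; see [HK, SC].

**Remark 2.1.** The condition $\mathrm{PI}(R_0)$ implies $\mathrm{PI}(kR_0)$ for every $k$, and at most exponential volume growth. For a ball $B$ of radius $r\le R_0$ the following hold, with constants depending on $C_0$.

* There is $\chi>1$ such that, for $p=1,2$ and $\varphi\in W_0^{1,p}(B)$,
$$\langle|\varphi|^{p\chi}\rangle_B^{1/\chi}\le C\langle r^p|\nabla\varphi|^p+|\varphi|^p\rangle_B.\tag{2.1}$$
* If $w\ge0$ and $\Delta w\ge-\lambda$ on $B$, with $\lambda\ge0$, then $\sup_{B/2}w\le C\langle w\rangle_B+Cr^2\lambda$. Bounded functions with bounded Laplacian satisfy uniform interior Hölder estimates.
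* If $M$ is noncompact, the solution $\tau\in W^{1,2}_0(B)$ of $-\Delta\tau=1$ satisfies $0\le\tau\le Cr^2$.
* For $t\le R_0^2$, the heat kernel has two-sided Gaussian bounds, and each $t^m\partial_t^mp_t$ has a Gaussian upper bound.

We also use De Giorgi's lemma: if $m_{j+1}\le(C8^jm_j)^\chi$ and $m_0\ge0$ is small in terms of $C$ and $\chi$, then $m_j\to0$.

In the rest of this section $M$ satisfies $\mathrm{PI}(1)$, we write $B_R=B(o,R)$, and $\mu$ is normalized so that $|B_1|=1$. We put $[v]_S=\max(\|v\|_{L^\infty(S)},\|\Delta v\|_{L^\infty(S)})$. Functions with locally bounded Laplacian belong to $C^1\cap W^{2,2}_{\rm loc}$.

Let $b$ be a smooth function on $[0,\infty)$ with $b(t)=t$ on $[0,1]$ and $\varepsilon\le b'\le1$ for some $\varepsilon>0$. Define $A(\xi)=b(|\xi|)\,\xi/|\xi|$.

**Lemma 2.2.** *There is $\Lambda_0=\Lambda_0(C_0)\ge1$, independent of $b$, with the following property. If $w\in C^1(B(y,1))$, $w\le1$, and $\operatorname{div}A(\nabla w)\ge\Lambda_0$ weakly in $\{w>0\}$, then $w(y)\le0$.*

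*Proof.* By iteration, it suffices to show that $w\le s^2$ on $B=B(y,s)$, with $s\le1$, implies $w\le s^2/4$ on $B/2$.

Put $t=|\nabla w|$. Test the inequality with $\psi^2(w-k)_+$, where $k>0$ and $\psi$ is a Lipschitz cutoff in $B$. Since $b(t)^2\le tb(t)$, we get
$$\frac12\int_{\{w>k\}}\psi^2\,tb(t)+\Lambda_0\int\psi^2(w-k)_+\le2s^4\int_{\{w>k\}}|\nabla\psi|^2.\tag{2.2}$$
Set
$$k_j=s^2\big(\tfrac14-2^{-j-3}\big),\qquad s_j=s\big(\tfrac12+2^{-j-2}\big),\qquad m_j=\frac{|\{w>k_j\}\cap B(y,s_j)|}{|B|}.$$
Taking $k=s^2/16$ in (2.2) gives $m_0\le C/\Lambda_0$.

Next take $k=k_j$, with $\psi=1$ on $B(y,s_{j+1})$, $\psi=0$ outside $B(y,s_j)$ and $|\nabla\psi|\le C2^j/s$. Since $st\le tb(t)+s^2$, the function $\varphi=\psi^2(w-k_j)_+$ satisfies
$$\langle s|\nabla\varphi|+\varphi\rangle_B\le C4^js^2m_j.$$
By (2.1) with $p=1$, it follows that $m_{j+1}\le(C8^jm_j)^\chi$. Hence $m_j\to0$ if $\Lambda_0$ is large. ∎

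From now on, $\Lambda=2\Lambda_0+1$.

**Lemma 2.3.** *Let $h$ be Lipschitz and supported in $B_R$, with $|h|\le1$. There is $u\in C^1\cap W^{2,2}(M)$, supported in $\overline B_{R+1}$, with $|u|\le1$, such that $f=\operatorname{div}A(\nabla u)$ satisfies*
$$|f|\le\Lambda,\qquad f=\Lambda\operatorname{sgn}(u-h)\quad\text{a.e. on }\{u\ne h\}.\tag{2.3}$$
*If $h\ge0$, then $u\ge0$.*

*Proof.* Minimize
$$\int\Big(\int_0^{|\nabla u|}b(t)\,dt+\Lambda|u-h|\Big)d\mu$$
over $W_0^{1,2}(B_{R+3})$. Truncation gives the bounds on $u$, and (2.3) is the Euler–Lagrange equation. The equation is uniformly elliptic with bounded right-hand side, so $u\in C^1\cap W^{2,2}_{\rm loc}(B_{R+3})$ by [LU].

Lemma 2.2, applied to $\pm u$, shows that $u(y)=0$ when $R+1\le d(o,y)\le R+2$. By minimality, $u$ also vanishes beyond this shell. ∎

The linear case gives a way to localize functions without losing control of their Laplacian.

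**Lemma 2.4.** *If $[v]_{B_{R+2}}\le1$, there is $\bar v$ supported in $\overline B_{R+3}$ with $\bar v=v$ on $B_R$ and $[\bar v]_M\le\Lambda$. If $v\ge0$, then $\bar v\ge0$.*

*Proof.* Apply Lemma 2.3 with $b(t)=t$ and $h=\eta v$, where $\eta$ is a cutoff supported in $B_{R+2}$ and equal to $1$ on $B_{R+1}$. Call the resulting function $\bar v$. For $y\in B_R$, Lemma 2.2 applies to $\pm(\bar v-v)/2$ and gives $\bar v(y)=v(y)$. ∎

The Bochner inequality with parameters $K$ and $n$ states that the quantity
$$\mathcal B(v,\phi)=\int\tfrac12|\nabla v|^2\Delta\phi+\Delta v\,\nabla v\cdot\nabla\phi+\phi\Big(\big(1-\tfrac1n\big)(\Delta v)^2-K|\nabla v|^2\Big)$$
is nonnegative for $\phi\ge0$.

**Proposition 2.5.** *Let $R\ge1$ and $a>0$. Suppose that $\int_{B_{R+6}}\rho_K\le a$ and $[v]_{B_{R+2}}\le1$. Then there are a set $E\subset B_R$ and a function $z\in W^{1,2}(M)$ such that, with $C=C(C_0,R,K)$:*

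(a) *$|\nabla v|\le C$ a.e. on $B_R\setminus E$, and $\int_E(1+|\nabla v|^2)\le Ca$;*

(b) *$z=\frac12|\nabla v|^2$ a.e. on $B_R\setminus E$, $0\le z\le C$, and $\int|\nabla z|^2\le C(1+a)$;*

(c) *$\mathcal B(v,\phi)\ge-Ca$ for every $\phi\ge0$ supported in $B_R$ with $[\phi]_M\le1$.*

*Proof.* By Lemma 2.4 and homogeneity, we may assume that $v$ is supported in $B_{R+4}$ and that $[v]_M\le1$.

Let $L\ge1$, and choose $b$ with $b(t)=t$ on $[0,L]$ and $b(t)\le2L+\varepsilon t$. Let $u$ be given by Lemma 2.3 with $h=v$, and put
$$t=|\nabla u|,\qquad Y=A(\nabla u),\qquad f=\operatorname{div}Y.$$
All three are supported in $B_{R+6}$. Until $L$ is fixed in Step 2, constants do not depend on $L$ or $\varepsilon$.

*Step 1: the identity for the flux.* We have
$$\int tb(t)=-\int fu\le C,\tag{2.4}$$
and hence $\varepsilon\int t^2\le C$. Since $|Y|^2\le8L^2+2\varepsilon^2t^2$ and $\rho_K$ is bounded on $B_{R+6}$, we can fix $\varepsilon$ so small that
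$$\int_S(\rho_K+|K|)|Y|^2\le CL^2(a+|S|)\qquad\text{for all measurable }S\subset B_{R+6}.\tag{2.5}$$
The number $\varepsilon$ depends on $M$ and $a$, but it enters no further estimate.

Put $Q=\operatorname{tr}(\nabla Y\circ\nabla Y)$. The matrix $DA$ is symmetric and positive, and $\nabla Y=DA\circ\nabla^2u$. Therefore
$$Q=|DA^{1/2}\,\nabla^2u\,DA^{1/2}|^2\ge0.$$
On $\{t<L\}$ we have $Y=\nabla u$, $\nabla_YY=t\nabla t$ and $Q=|\nabla^2u|^2\ge f^2/n$.

For smooth vector fields,
$$\operatorname{div}\big(\nabla_YY-(\operatorname{div}Y)Y\big)=Q-(\operatorname{div}Y)^2+\operatorname{Ric}(Y,Y).$$
Our field $Y$ can be approximated by smooth ones uniformly and in $W^{1,2}$. Hence, for every bounded $\theta\in W^{1,2}_{\rm loc}$,
$$\int\theta\big(Q-f^2+\operatorname{Ric}(Y,Y)\big)+\int(\nabla_YY-fY)\cdot\nabla\theta=0.\tag{2.6}$$

*Step 2: the set of large gradients.* Let $L/4\le k<k'\le L$, and take $\theta=\min\{(t-k)_+,\,k'-k\}$ in (2.6). Since $Q\ge0$,
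$$\int t|\nabla\theta|^2\le\int\theta\big(f^2-\operatorname{Ric}(Y,Y)\big)+\Lambda\int t|\nabla\theta|.$$
Where $\nabla\theta\neq0$ we have $L/4\le t\le L$. So (2.5) and Young's inequality give
$$\int|\nabla\theta|^2\le CL^2\big(a+|\{t>k\}|\big).\tag{2.7}$$
By (2.1) with $p=2$,
$$(k'-k)^2\,|\{t>k'\}|^{1/\chi}\le CL^2\big(a+|\{t>k\}|\big).$$
Put $m_j=|\{t>\frac L2(1-2^{-j-1})\}|$. Then $m_{j+1}\le(C4^j(a+m_j))^\chi$, and $m_0\le C/L^2$ by (2.4).

Now fix $L=L(C_0,R,K)$ large. If $m_j>a$ for every $j$, De Giorgi's lemma gives $m_j\to0$, which is impossible. Thus $m_j\le a$ for some $j$. Setting $\Theta=\min\{(2t/L-1)_+,1\}$ and using (2.7), we obtain
$$|\{t>L/2\}|\le a,\qquad\int|\nabla\Theta|^2\le Ca.\tag{2.8}$$
It follows that
$$\int\Theta\,tb(t)=-\int u\,(\Theta f+Y\cdot\nabla\Theta)\le Ca,$$
and therefore
$$\int_{\{t\ge L\}}(t+|Y|^2)\le Ca.\tag{2.9}$$

*Step 3: comparison of $Y$ and $\nabla v$.* Let
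$$U=\Big\{x:\ \sup_{s\le2}\,\langle t\mathbf 1_{\{t\ge L\}}\rangle_{B(x,s)}>1\Big\}.$$
This set is bounded, and $|U|\le Ca$ by (2.9) and the maximal inequality. Summing the $L^1$-Poincaré inequality over dyadic balls shows that $u$ is $C$-Lipschitz on $M\setminus U$.

Extend $u|_{M\setminus U}$ to a $C$-Lipschitz function $\tilde u$ with $|\tilde u|\le1$. Outside $U\cup\{t\ge L\}$ we have $\nabla\tilde u=Y$ almost everywhere, so (2.9) gives
$$\|Y-\nabla\tilde u\|_2^2\le Ca.$$
By (2.3), $(f-\Delta v)(u-v)\ge0$. Hence
$$\int(Y-\nabla v)\cdot\nabla(\tilde u-v)=-\int(f-\Delta v)(\tilde u-v)\le\int_U|f-\Delta v|\,|\tilde u-u|\le Ca.$$
Writing $Y-\nabla v=(Y-\nabla\tilde u)+\nabla(\tilde u-v)$, we conclude that
$$\|Y-\nabla v\|_2^2\le Ca.\tag{2.10}$$

*Step 4: the contact set.* Let $T_\delta(s)=\max\{-1,\min\{1,s/\delta\}\}$. Test the equation $\operatorname{div}(Y-\nabla v)=f-\Delta v$ with $(1-\Theta)T_\delta(u-v)$.

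Where $\Theta<1$ we have $Y-\nabla v=\nabla(u-v)$, so the term containing $T_\delta'$ can be discarded. Letting $\delta\to0$ and using (2.3), (2.8) and (2.10), we find
$$(\Lambda-1)\int_{\{u\ne v\}}(1-\Theta)\le\|Y-\nabla v\|_2\,\|\nabla\Theta\|_2\le Ca.$$
Thus
$$E=B_R\cap\big(\{u\ne v\}\cup\{t>L/2\}\big)$$
has measure at most $Ca$. Almost everywhere on $B_R\setminus E$ we have $\nabla v=\nabla u=Y$, and consequently $\Delta v=f$. Together with (2.9) and (2.10), this proves (a).

Define
$$z=\int_0^t s\big(1-\min\{(2s/L-1)_+,1\}\big)\,ds,$$
so that $\nabla z=(1-\Theta)\nabla_YY$. Taking $\theta=1$ in (2.6) gives $\int Q\le C(1+a)$. This proves (b).

*Step 5: the Bochner inequality.* Take $\theta=\phi(1-\Theta)$ in (2.6). By (2.8), the term containing $\nabla\Theta$ has absolute value at most $Ca$. Where $\Theta<1$, we have $Q\ge f^2/n$ and $\operatorname{Ric}(Y,Y)\ge K|Y|^2-L^2\rho_K$. Therefore
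$$\int z\Delta\phi+(1-\Theta)\Big(fY\cdot\nabla\phi+\phi\big((1-\tfrac1n)f^2-K|Y|^2\big)\Big)\ge-Ca.$$
Outside $E$, this integrand agrees almost everywhere with that of $\mathcal B(v,\phi)$. On $E$, both are bounded by $C(1+|\nabla v|^2+|\nabla\phi|^2)$. Part (a), applied to $\phi$, gives $\int_E|\nabla\phi|^2\le C(|E|+a)$. This proves (c). ∎

## 3. Gradient estimates

We now prove Theorem A and Corollary B. The main point is that the error in Proposition 2.5(c) is linear in the curvature, so that it can be summed over scales. We first pass from one scale to the next.

**Lemma 3.1.** *In the setting of Section 2, suppose that $M$ is noncompact. Let $v$ and $\Delta v$ be bounded on $B_{20}$, and put*
$$e=|\nabla v|^2,\qquad\delta=\|\Delta v\|_{L^\infty(B_{20})},\qquad H^2=\langle e\rangle_{B_{20}}+\delta^2.$$
*There are constants $C_1,C\ge1$, depending only on $C_0$, such that for every $\ell\ge0$ the number $\ell'=\ell+C_1\langle(e-\ell)_+\rangle_{B_{20}}$ satisfies*
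$$\langle(e-\ell')_+\rangle_{B_1}\le CH^2\int_{B_{14}}\rho+CH\delta.$$

*Proof.* We may assume that $H<\infty$. Let $\mathcal R=H^2\int_{B_{14}}\rho+H\delta$. After subtracting a constant from $v$, Remark 2.1 and the Poincaré inequality give $[v]_{B_{10}}\le CH$. Proposition 2.5(c), with $K=0$ and $R=8$, then yields
$$\int e\,\Delta\phi\ge-C\mathcal R\,[\phi]_M\qquad\text{for }\phi\ge0\text{ supported in }B_8.\tag{3.1}$$

We construct a suitable test function. Let $S\subset B_1$ have positive measure, and let $\lambda=C_2|S|$, with $C_2$ to be chosen. Let $\phi$ minimize
$$\int\tfrac12|\nabla\phi|^2+\lambda|\phi|-\mathbf 1_S\phi$$
over $W_0^{1,2}(B_7)$. Then $\phi\ge0$ and $\Delta\phi=\sigma-\mathbf 1_S$, where $|\sigma|\le\lambda$ and $\sigma=\lambda$ on $\{\phi>0\}$. On $\{\phi=0\}$ we have $\Delta\phi=0$ almost everywhere, so $\sigma\ge0$.

Thus $-\Delta\phi\le\mathbf 1_S$. If $\tau$ is the function associated with $B_7$ in Remark 2.1, it follows that
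$$\phi\le\tau\le C,\qquad\int\phi\le\int_S\tau\le C|S|.$$

Let $3\le d(o,y)\le5$. Since $\phi$ is subharmonic on $B(y,2)$, we have $\phi\le C_3|S|$ on $B(y,1)$, with $C_3$ independent of $C_2$. Choose $C_2=C_3\Lambda_0$. Lemma 2.2, applied to $\phi/(C_3|S|)$, gives $\phi(y)=0$.

By minimality, $\phi$ is supported in $\overline B_3$. In particular, $\int\sigma=|S|$ and $[\phi]_M\le C$. Now (3.1) gives
$$\int_Se\le\int\sigma e+C\mathcal R\le|S|\Big(\ell+C_2\int_{B_7}(e-\ell)_+\Big)+C\mathcal R\le\ell'|S|+C\mathcal R,$$
provided that $C_1\ge C_2|B_{20}|$. To conclude, take $S=B_1\cap\{e>\ell'\}$. ∎

*Proof of Theorem A.* If $M$ is compact, replace it by $M\times\mathbb R$. This changes $C_0$ and $W$ only in a controlled way, and none of our constants depends on the dimension. By scaling, we may assume that $R=2$. Put
$$e=|\nabla v|^2,\qquad D=\sup_B|\Delta v|,\qquad r_j=20^{-j},\qquad B^j=B(x,r_j),$$
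and define
$$\ell_0=D^2,\qquad\ell_{j+1}=\ell_j+C_1\langle(e-\ell_j)_+\rangle_{B^j}.$$
Both $D^2$ and $\langle e\rangle_{B^j}$ are at most $\ell_{j+1}$.

Apply Lemma 3.1 to $v/r_{j+1}$ in the metric $r_{j+1}^{-2}g$, with $\ell=\ell_j$. We obtain
$$\ell_{j+2}\le\ell_{j+1}\big(1+C(a_j+r_j)\big),\qquad a_j=r_j^2\langle\rho\rangle_{B(x,\,0.7r_j)}.$$
By doubling,
$$a_j\le C\int_{0.7r_j}^{r_j}r\langle\rho\rangle_{B(x,r)}\,dr,$$
so $\sum_ja_j\le CW(x,2)$. Therefore
$$e(x)=\lim_j\langle e\rangle_{B^j}\le C\ell_1e^{CW(x,2)}.$$
Finally, Caccioppoli's inequality gives $\ell_1\le C(\sup_B|v|^2+D^2)$. ∎

*Proof of Corollary B.* Apply Theorem A on $B(x,\sqrt t)$ to $v=p_t(\cdot,y)$. The Gaussian bounds for $p_t$ and for $\Delta p_t=\partial_tp_t$ give the first estimate.

Schur's test then yields $\|\nabla P_t\|_{p\to p}\le Ct^{-1/2}$ for $1\le p\le\infty$ and $t\le R_0^2$. The second estimate follows from
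$$v=P_{r^2}v-\int_0^{r^2}P_t\Delta v\,dt.$$

For the last assertion, we use [ACDH, Theorem 1.4]. It states that on a complete noncompact doubling manifold, the Gaussian upper bounds for $p_t$ and $\nabla p_t$ at all times imply that the Riesz transform is bounded for $1<p<\infty$. ∎

## 4. Limit spaces

In this section we prove Theorem C. We use the following compactness theorem from [CMT1, Section 1], which builds on work of Kasue.

Under a uniform $\mathrm{PI}(1)$ condition, and after passing to a subsequence, the Dirichlet energies of $M_i$ converge in the sense of Mosco to a regular, strongly local Dirichlet form $\mathcal E$ on $L^2(X,\mu)$. Its intrinsic distance $d'$ is bi-Lipschitz equivalent to $d$. The form satisfies local doubling and $L^2$-Poincaré inequalities, and the heat kernels converge locally uniformly.

We write $\Delta$, $P_t$ and $\Gamma$ for the generator, semigroup and energy measure of $\mathcal E$. Functions in $C_c(X)$ are always approximated uniformly by functions on $M_i$ with uniformly bounded supports.

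*Proof of Theorem C(1).* Let $f,\psi\in C_c(X)$ with $\psi\ge0$, and choose approximations $f_i$ and $\psi_i\ge0$. For $0<s<t$, put
$$v_i=P_{t-s}f_i,\qquad\phi_i=P_s\psi_i,\qquad I_i(s)=\tfrac12\int v_i^2\phi_i\,d\mu_i.$$
Integration by parts gives
$$\begin{aligned}\mathcal B(v_i,\phi_i)&=\int\tfrac12|\nabla v_i|^2\Delta\phi_i-\phi_i\Big(\nabla v_i\cdot\nabla\Delta v_i+\tfrac1n(\Delta v_i)^2+K|\nabla v_i|^2\Big)\\&=\tfrac12I_i''-KI_i'-\tfrac1n\int(\Delta v_i)^2\phi_i.\end{aligned}$$
The last expression converges to its analogue on $X$, by the convergence of the heat kernels and the Gaussian bounds on their time derivatives.

Lemma 2.4 provides compactly supported functions $\bar\phi_i\ge0$, equal to $\phi_i$ on $B(o_i,R)$, with $[\bar\phi_i]$ bounded independently of $i$ and $R$. For fixed $R$, Proposition 2.5(c) gives
$$\liminf_i\mathcal B(v_i,\bar\phi_i)\ge0.$$
Moreover,
$$|\mathcal B(v_i,\phi_i-\bar\phi_i)|\le C\int_{M_i\setminus B(o_i,R)}\big(|\nabla v_i|^2+|\nabla\Delta v_i|^2+|\Delta v_i|^2\big).$$
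By the Gaussian bounds and Caccioppoli's inequality, the right-hand side tends to zero as $R\to\infty$, uniformly in $i$. Thus, on $X$,
$$I''\ge2KI'+\frac2n\int(\Delta P_{t-s}f)^2\,P_s\psi\,d\mu.$$

By density, this is the Bakry–Émery condition $\mathrm{BE}(K,n)$ in the semigroup form of [AGS, Section 2]. Doubling and the Poincaré inequality imply that $P_t$ preserves mass and that functions with bounded energy density have continuous representatives. Under these conditions, [AGS] and [EKS] show that $(X,d',\mu)$ is an $\mathrm{RCD}^*(K,n)$ space whose canonical Dirichlet form is $\mathcal E$. ∎

Call a sequence of functions $v_i$ on $M_i$ *admissible* if $\sup_i[v_i]_{B(o_i,R)}<\infty$ for every $R$. By Remark 2.1, such a sequence has a locally uniformly convergent subsequence. For a $k$-tuple $\mathbf v=(v^1,\dots,v^k)$, put
$$G(\mathbf v)=(\nabla v^\alpha\cdot\nabla v^\beta)_{\alpha,\beta},\qquad D(\mathbf v)=\min\{1,\det G(\mathbf v)\},$$
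with $D=1$ when $k=0$. On the limit space, these quantities are defined using the density of $\Gamma$.

**Lemma 4.1.** *Under the hypothesis of Theorem C(1), let $\mathbf v_i$ be an admissible $k$-tuple converging locally uniformly to $\mathbf v$. Then, weakly as measures,*
$$\Delta\mathbf v_i\,\mu_i\to\Delta\mathbf v\,\mu,\qquad G(\mathbf v_i)\mu_i\to G(\mathbf v)\mu,\qquad D(\mathbf v_i)\mu_i\to D(\mathbf v)\mu.$$

*Proof.* By Lemma 2.4, we may assume that the supports are uniformly bounded. The first assertion follows from the convergence of the resolvents.

For a component $v_i$, the identity
$$\int\phi\,|\nabla v_i|^2=\int\tfrac12v_i^2\Delta\phi-\phi\,v_i\Delta v_i$$
passes to the limit when $\phi=P_s\psi_i$. Letting $s\to0$ and polarizing gives the second assertion.

By Proposition 2.5(a) and (b), $|\nabla v_i|^2$ differs by $o(1)$ in $L^1_{\rm loc}$ from a sequence bounded in $L^\infty\cap W^{1,2}$. The uniform Poincaré inequality makes the latter sequence strongly precompact. Hence $G(\mathbf v_i)$ converges strongly in $L^1_{\rm loc}$, which gives the third assertion. ∎

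*Proof of Theorem C(2).* We may assume that $X$ is not a point and that $\rho\mu_i$ converges weakly to a Radon measure $\nu$. Fix a Borel set $S\subset X$ of positive measure. We first find a subset of $S$ of positive measure that embeds bi-Lipschitzly in some $\mathbb R^k$ with $k\le n$.

*Step 1: choice of the map.* Let $k$ be the largest integer with the following property: along some subsequence, there is an admissible $k$-tuple $\mathbf v_i$ such that $D(\mathbf v_i)\mu_i\to D_\infty\mu$, where $D_\infty$ does not vanish almost everywhere on $S$. Clearly $k\le n$. Fix such a sequence. We may also assume that $\mathbf v_i\to\mathbf v$ locally uniformly and that $G(\mathbf v_i)\mu_i$ converges to a matrix-valued measure $\mathbf G$.

If $x_i\to x$ and $r,N>0$, the maximality of $k$ gives
$$\limsup_i\ \sup_{[w]_{M_i}\le N}\ \int_{B(x_i,r)}D(\mathbf v_i,w)\,d\mu_i\le\mu(\overline B(x,r)\setminus S).\tag{4.1}$$
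Indeed, any weak limit of the integrands is at most $1$ and vanishes almost everywhere on $S$.

By the differentiation theorem for doubling measures, almost every $x\in S\cap\{D_\infty>0\}$ has the following properties:

* it is a density point of $S$ and a Lebesgue point of $D_\infty$;
* $\nu(B(x,r))=O(\mu(B(x,r)))$ as $r\to0$;
* $|\mathbf G-G_0\mu|(B(x,r))=o(\mu(B(x,r)))$ for some matrix $G_0$.

*Step 2: blow-up.* Fix such a point $x$, and let $y_j\to x$ with $r_j=d(x,y_j)>0$. For an index $i=i(j)$, let $M_j'$ be $M_i$ with metric $r_j^{-2}g_i$, base point $x_i$ and normalized measure. Put $\mathbf u_j=(\mathbf v_i-\mathbf v_i(x_i))/r_j$.

Choose $i(j)$ so large that, after rescaling, the preceding limits are attained up to an error $1/j$ on balls of radius at most $j$. This includes (4.1) with $N=j/r_j$ and $r=r_j,2r_j,\dots,jr_j$. Then, on balls of any fixed radius in $M_j'$:

* $\int\rho\to0$, and $\Delta\mathbf u_j\to0$ uniformly;
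* $G(\mathbf u_j)\to G_0$ and $D(\mathbf u_j)\to D_\infty(x)$ weakly;
* $\int D(\mathbf u_j,w_j)\to0$ whenever $[w_j]_{M_j'}$ is bounded.

The sequence $\mathbf u_j$ is admissible, by the Poincaré inequality and Remark 2.1. By part (1), a subsequence of $M_j'$ converges to a space $Z$ that is $\mathrm{RCD}^*(0,n)$ for its intrinsic distance. By Lemma 4.1, $\mathbf u_j$ subconverges to a harmonic map $\mathbf u$ with $G(\mathbf u)=G_0$ and $\det G_0>0$.

We apply Gigli's splitting theorem in its functional form [Gi, ABS]: harmonic functions with orthonormal gradients on an $\mathrm{RCD}^*(0,n)$ space are the coordinates of a Euclidean factor. Thus $Z=\mathbb R^k\times Z'$, and $G_0^{-1/2}\mathbf u$ is the first projection.

Let $w=P_s\psi$, with $\psi\in C_c(Z)$. Lemma 4.1 and the third property above give
$$0=\det G(\mathbf u,w)=\det G_0\,|\nabla_{Z'}w|^2.$$
So $w$ is constant along $Z'$. Letting $s\to0$, the same holds for every $\psi$, and hence $Z'$ is a point.

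Thus $\mathbf u$ is injective. The points $y_j$ subconverge to a point of $Z$ different from the base point, so $|\mathbf v(y_j)-\mathbf v(x)|/r_j$ subconverges to a finite nonzero number. Since the sequence $y_j$ was arbitrary,
$$0<\liminf_{y\to x}\frac{|\mathbf v(y)-\mathbf v(x)|}{d(x,y)}\le\limsup_{y\to x}\frac{|\mathbf v(y)-\mathbf v(x)|}{d(x,y)}<\infty.$$

*Step 3: conclusion.* The points satisfying the last inequalities are covered by countably many Borel sets on which $\mathbf v$ is bi-Lipschitz. One of these sets meets $S$ in positive measure. By exhaustion, almost all of $X$ is covered by countably many sets $E$ that admit bi-Lipschitz maps $\varphi:E\to\mathbb R^k$ with $k\le n$.

It remains to consider the measure. The space $X$ is locally doubling and supports a Poincaré inequality, so it has a differentiable structure [Ch]. After subdividing $E$, let $\zeta:E\to\mathbb R^m$ be one of its charts. Differentiating $\varphi$ with respect to $\zeta$ gives
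$$d(x,y)\le C_x|\zeta(x)-\zeta(y)|$$
for almost every $x\in E$ and all $y\in E$ close to $x$. After a further countable subdivision, $\zeta$ is therefore bi-Lipschitz on $E$.

By [DMR], a chart pushes $\mu$ forward to a measure that is absolutely continuous with respect to Lebesgue measure. Hence $\mu|_E\ll\mathcal H^m$. If $\mu(E)>0$, this also forces $m\le k\le n$. ∎

## 5. Two counterexamples

We finish with the proof of Theorem D. The first construction joins two Euclidean spaces by many small necks.

*Proof of Theorem D(1).* Fix a smooth, positive, even function $\omega$ with $\omega(s)=|s|$ for $|s|\ge2$. The metric
$$ds^2+\varepsilon^2\omega(s/\varepsilon)^2g_{S^{n-1}}$$
on $\mathbb R\times S^{n-1}$ joins two copies of $\mathbb R^n\setminus B(0,2\varepsilon)$ by a neck. It satisfies $\rho\le C\varepsilon^{-2}$ on the neck and is flat elsewhere.

For large integers $m$, define $\varepsilon_m$ by $m^n\varepsilon_m^{n-2}=1$, so that $m\varepsilon_m\to0$. Choose unit cubes $Q_m\subset\mathbb R^n$ at mutual distance at least $10$, and divide $Q_m$ into $m^n$ equal cubes. Join two copies of $\mathbb R^n$ by a neck of size $\varepsilon_m$ at the centre of each small cube. The resulting manifold is complete and satisfies $|B(x,r)|\asymp r^n$.

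Each neck carries curvature $\int\rho\le C\varepsilon_m^{n-2}$. A ball of radius $r\le1$ meets necks for at most one value of $m$, and it meets at most $C(1+m^nr^n)$ of them. Hence
$$\langle\rho\rangle_{B(x,r)}\le C\min\{\varepsilon_m^{-2},\varepsilon_m^{n-2}r^{-n}\}+C,$$
and $\sup_xW(x,1)<\infty$.

Around each neck over $Q_m$, consider the harmonic function
$$h(s)=c\int_{-\infty}^{s/\varepsilon_m}\omega^{1-n},$$
with $c$ chosen so that $h(+\infty)=1$. For $|s|\ge2\varepsilon_m$, it differs from $\mathbf 1_{\{s>0\}}$ by a constant multiple of $(\varepsilon_m/|s|)^{n-2}$.

Define $v_m$ as follows. Away from the necks over $Q_m$, it is zero on the second sheet. On the first sheet it is a translate of a fixed cutoff, equal to $1$ on $Q_m$ and supported within distance $1$ of it. Around each neck over $Q_m$, it equals $h$ for $|s|\le1/(8m)$, and we interpolate to $\mathbf 1_{\{s>0\}}$ with a cutoff on $1/(8m)\le|s|\le1/(4m)$.

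In the interpolation region, $|\Delta v_m|\le Cm^2(m\varepsilon_m)^{n-2}=C$. Thus $v_m$ and $\Delta v_m$ are bounded in every $L^p$, uniformly in $m$. On the other hand, $\|\nabla v_m\|_\infty\ge c/\varepsilon_m$, and for $2<p<\infty$,
$$\|\nabla v_m\|_p^p\ge c\,m^n\varepsilon_m^{n-p}=c\,\varepsilon_m^{2-p}\to\infty.\qquad∎$$

The second construction concentrates the curvature of a periodic surface near a discrete set.

*Proof of Theorem D(2).* Identify opposite sides of a regular octagon. This gives a flat surface of genus two with one cone point, near which the metric is $ds^2+9s^2d\theta^2$. Replace it there by
$$g_\delta=ds^2+c(s/\delta)^2s^2d\theta^2,$$
where $c$ is smooth, $1\le c\le3$, $c=1$ near $0$, and $c=3$ on $[1,\infty)$. The metrics $g_\delta$ are smooth and uniformly bi-Lipschitz to each other. Their curvature is $O(\delta^{-2})$ and is supported on a set of area $O(\delta^2)$.

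The fundamental group of the surface maps onto the free group on two generators, and hence onto the discrete Heisenberg group. Let $\Sigma$ be the corresponding covering. Since the deck group has polynomial growth, the lifted metrics satisfy $\mathrm{PI}(\infty)$ by [CS]. The constant is independent of $\delta$, by bi-Lipschitz invariance.

Let $M_i=(\Sigma,i^{-2}g_{\delta_i})$ with $\delta_i=e^{-i}$. For $0<q<1$,
$$\int_{B(o_i,R)}\rho^q\,d\mu_i\le C_R\,i^{2q}\delta_i^{2-2q}\to0.$$
A subsequence converges to a space bi-Lipschitz to the Heisenberg group with its Carnot–Carathéodory distance [Pa1]. The limit measure is comparable to $\mathcal H^4$. By Pansu's differentiation theorem [Pa2], no subset of positive measure of this space embeds bi-Lipschitzly in a Euclidean space. In particular, both conclusions of Theorem C fail.

For $n>2$, multiply $\Sigma$ by a fixed flat torus of dimension $n-2$ before rescaling. ∎
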